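\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\cube}{\mathsf{cube}}
\newcommand{\tp}{\mathsf{top}}
\newcommand{\kzC}{\textsc{$(k,z)$-Clustering}}

\title{\bf Coresets for Clustering in Symmetric Norms:\\ Cubes are the Only Obstruction}
\author{Claude}
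\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\eps$-coreset for \kzC{} is a weighted subset of the data that preserves the cost of every set of $k$ centers. In Euclidean space its optimal size is known and does not depend on the dimension $d$. We determine the dependence on $d$, up to polylogarithmic factors and a constant rescaling of $\eps$, for \emph{every} symmetric norm on $\R^d$.
Let $\cube(K)$ be the largest number of disjoint copies of a nonzero vector whose sum has at most $K$ times its norm. Some inputs require coresets of size $\Omega(k\cdot\cube(\Omega(1/\eps)))$, and one round of importance sampling gives size $k\cdot\cube(O(1/\eps))\cdot\poly(\log(kd)/\eps)$.
For $\ell_p$ with any finite $p$, a finer bound gives size $\tilde O(k\eps^{-z-\max\{p,2\}})$ with no dependence on $d$, and we prove a matching lower bound for large $k$. This answers a question of Huang and Vishnoi.
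The main tool is a short description of an arbitrary center that determines its approximate distances to given points. It takes the place of Euclidean dimension reduction.
We also show that logarithms of $d$ cannot be removed in general, and that the characterization fails for matrices: the nuclear norm contains no large cubes, yet it has no coresets of size $\poly(k/\eps)\cdot d^{0.99}$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

This paper asks which norms on $\R^d$ admit small coresets for clustering. The power $z\ge1$ is a constant throughout. Implicit constants may depend on $z$, and on $p$ where it appears.

\paragraph{\kzC{} in a normed space.}
Let $E=(\R^d,\|\cdot\|)$ and let $X\subseteq E$ have $n$ points. A \emph{center set} is a nonempty set $C\subseteq E$ of at most $k$ points. The task is to minimize
\[
\cost(X,C):=\sum_{x\in X}\dist(x,C)^z,\qquad \dist(x,C):=\min_{c\in C}\|x-c\|.
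\]
The cases $z=1$ and $z=2$ are \textsc{$k$-Median} and \textsc{$k$-Means}. We call $E$ \emph{symmetric} if permuting coordinates and changing their signs preserves the norm. Examples are the $\ell_p$, Orlicz, Lorentz and top-$t$ norms, together with their sums, maxima and duals.

\paragraph{Coresets.}
A coreset can replace $X$ as the input to any clustering algorithm.

\begin{definition}[\bf Coreset~\cite{LS10,FL11}]
An $\eps$-coreset of $X$ is a subset $S\subseteq X$ with weights $w:S\to\R_{\ge0}$ such that every center set $C$ satisfies
\[
\cost(S,C):=\sum_{x\in S}w(x)\dist(x,C)^z\in(1\pm\eps)\cost(X,C).
\]
Let $\size_E(k,\eps)$ be the least $s$ such that every finite $X\subseteq E$ has an $\eps$-coreset of at most $s$ points.
\end{definition}

For the Euclidean norm, a line of work~\cite{FSS13,SW18,HV20,CSS21,CLSS22} removed the dependence on $d$ and reached size $\tilde O(k\eps^{-z-2})$. This is optimal for large $k$~\cite{HLW24}, and the remaining range of $k$ was settled recently~\cite{HHLX26}. For an arbitrary norm, the bound for doubling metrics gives size $\tilde O(kd\eps^{-\max\{2,z\}})$~\cite{CSS21}.

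Much less is known in between. Huang and Vishnoi~\cite{HV20} reduced $\ell_p$ with $p<2$ to the Euclidean case, noted that $\ell_\infty$ forces a dependence on $d$, and asked about constant $p>2$. The Euclidean proofs use orthogonal projections or terminal embeddings~\cite{NN19}, and dimension reduction of this kind already fails in $\ell_1$~\cite{BC05}. So they do not explain which property of a norm makes its coresets small.

\subsection{Our contributions}

We identify this property for symmetric norms. Write $v^{\oplus m}$ for the sum of $m$ copies of $v$ placed on disjoint sets of coordinates.

\begin{definition}[\bf Cube size]\label{def:cube}
Let $E$ be symmetric. For $m\le d$, let $\kappa(m)$ be the minimum of $\|v^{\oplus m}\|/\|v\|$ over all $v\ne0$ with at most $d/m$ nonzero coordinates. For $m>d$, let $\kappa(m)=\infty$. For $K\ge1$ put
\[
\cube_E(K):=\max\{m:\kappa(m)\le K\},\qquad
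\Lambda_E(K):=\max\Big\{\frac{m}{\kappa(m)^2}:\kappa(m)\le K\Big\}.
\]
\end{definition}

The $m$ copies span $\ell_\infty^m$ with distortion at most $\kappa(m)$, which explains the name. The second parameter compares $E$ with Euclidean space, where $\Lambda_E\equiv1$. It satisfies $\cube_E(K)/K^2\le\Lambda_E(K)\le\cube_E(K)$.

\begin{theorem}[\bf Upper bound; see Theorem~\ref{thm:main}]\label{thm:upper}
In every symmetric space $E$, importance sampling constructs an $\eps$-coreset of size
\[
O\Big(k\eps^{-2}\min\{\eps^{-z},k\}\cdot\Lambda_E\big(O(1/\eps)\big)\cdot\log^7(kd/\eps)\Big).
\]
\end{theorem}

\begin{theorem}[\bf Lower bound]\label{thm:lower}
Let $E$ be symmetric, $0<\eps\le1/100$ and $K=1/(100\eps)$.
\begin{enumerate}
\item For every $k$, $\size_E(k,\eps)=\Omega(k\cdot\cube_E(K))$.
\item Let $m\ge1$ and $2\le T\le K^z/2$ be integers with $k\ge2mT$. Suppose that $\|v^{\oplus m}\|\le K\|v\|$ for some $v\neq0$ with at most $d/((T+1)m)$ nonzero coordinates. Then $\size_E(k,\eps)=\Omega(kmT)$.
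\end{enumerate}
\end{theorem}

Together they give the following characterization, valid for each symmetric norm separately:
\begin{equation}\label{eq:char}
\Omega\big(k\cdot\cube_E(\Omega(1/\eps))\big)\ \le\ \size_E(k,\eps)\ \le\ k\cdot\cube_E(O(1/\eps))\cdot\poly\big(\log(kd)/\eps\big).
\end{equation}
For many norms the two theorems also give the optimal power of $\eps$; see Table~\ref{tab}. For $\ell_p$ we can remove $d$ entirely, which answers the question of~\cite{HV20}. Write $\bar p:=\max\{p,2\}$.

\begin{corollary}[\bf Optimal coresets in $\ell_p$]\label{cor:lp}
For constant $1\le p<\infty$, every $d$ and $\eps\in(0,1/2)$,
\[
\size_{\ell_p^d}(k,\eps)=O\big(k\eps^{-\bar p}\min\{\eps^{-z},k\}\log^7(k/\eps)\big).
\]
If $\eps$ is below a small constant, $k\ge\eps^{-z-\bar p}$ and $d$ is large enough, then $\size_{\ell_p^d}(k,\eps)=\Omega(k\eps^{-z-\bar p})$.
\end{corollary}

\begin{table}[t]
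\centering
\caption{Coreset sizes up to logarithmic factors. Our bounds involve $\log d$ only in the last three rows. Starred bounds assume that $k$ and $d$ are large. The previous bound for $p<2$ combines~\cite{CLSS22} with the reduction of~\cite{HV20}, applied to the Euclidean metric $\|x-y\|_p^{p/2}$.}\label{tab}
\smallskip
\small
\begin{tabular}{llll}
\toprule
Norm & Previous upper bound & Our upper bound & Our lower bound\\
\midrule
$\ell_p$, $1\le p<2$ & $k\eps^{-2z/p-2}$ & $k\eps^{-z-2}$ & $k\eps^{-z-2}$ $(*)$\\
$\ell_p$, $2<p<\infty$ & $kd\eps^{-\max\{2,z\}}$ \cite{CSS21} & $k\eps^{-z-p}$ & $k\eps^{-z-p}$ $(*)$\\
$\ell_{p,1}$, weak $\ell_p$, $p\ge2$ & $kd\eps^{-\max\{2,z\}}$ & $k\eps^{-z-p}$ & $k\eps^{-z-p}$ $(*)$\\
top-$t$ & $kd\eps^{-\max\{2,z\}}$ & $k\eps^{-z-2}d/t$ & $kd/t$\\
any symmetric norm & $kd\eps^{-\max\{2,z\}}$ & $k\eps^{-z-2}\Lambda_E(O(1/\eps))$ & $k\cdot\cube_E(\Omega(1/\eps))$\\
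\bottomrule
\end{tabular}
\end{table}

One might hope to remove $\log d$ from \eqref{eq:char}, or to extend it to all norms without large copies of $\ell_\infty^m$. Both are impossible. Let $S_p^d$ be the space of real $d\times d$ matrices under the Schatten $p$-norm, the $\ell_p$ norm of the singular values. It has cotype $\bar p$ uniformly in $d$~\cite{TJ74}, so it contains $\ell_\infty^m$ with distortion $K$ only when $m=O(K^{\bar p})$.

\begin{theorem}[\bf Limits of the characterization]\label{thm:limits}\leavevmode
\begin{enumerate}
\item The weak $\ell_2$ norm has $\Lambda_E\equiv1$, but $\size_E(k,0.01)=\Omega(k\log d)$.
\item For every $p\in[1,\infty)\setminus\{2\}$ there is $\eps_p>0$ with $\size_{S_p^d}(k,\eps_p)=\Omega(k\log d)$.
\item If $p\in[1,\infty)$ is not an even integer, then there are no constants $a,\beta>0$ such that $\size_{S_p^d}(1,\eps)=O(\eps^{-a}d^{1-\beta})$ for all $d$ and $\eps$.
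\end{enumerate}
\end{theorem}

Two gaps remain. For a general symmetric norm, the two sides of \eqref{eq:char} differ by a factor of up to $\eps^{-z-2}$, besides logarithms. For $\ell_p$, we do not determine the optimal size when $k$ is a small power of $1/\eps$; in that range a better bound is known for $p=2$~\cite{HLW24}.

\subsection{Other related works}

Importance sampling for clustering is due to Langberg and Schulman~\cite{LS10} and Feldman and Langberg~\cite{FL11}. Our analysis of the sample follows~\cite{FL11} in comparing each point with its approximate center, and follows~\cite{CLSS22,BCPSS24} in its use of chaining. Describing a center relative to its nearest data point is familiar from terminal embeddings~\cite{NN19}. The second part of Theorem~\ref{thm:lower} adapts the Euclidean construction of Huang, Li and Wu~\cite{HLW24}, in which one center acts on many clusters.

All symmetric norms have been treated at once in streaming~\cite{BBCKY17}, by the level-set sampling of~\cite{IW05}, and in near neighbor search~\cite{ANNRW17}, by a reduction to top-$t$ norms. We use both ideas. Coordinated samples for estimating $\ell_p$ distances appear in~\cite{Coh14}, and asymmetric sketches for $\ell_p$ appear in~\cite{BBMWWZ24}. Sampling the terms of a telescoping sum at different rates is the multilevel Monte Carlo method~\cite{Gil08}. The function $\kappa$ is a finite-dimensional form of the dilation function that defines the upper Boyd index~\cite{LT79}.

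Bri\"et, Naor and Regev~\cite{BNR12} used locally decodable codes to find cubes in tensor products. We use such codes in a space that has no cubes. The special role of even $p$ for Schatten norms is known in streaming~\cite{LW16}.

\section{Our notions of cube size and distance entropy}

\paragraph{Rearrangements.}
For $u\in\R^d$, let $u^*_1\ge\dots\ge u^*_d$ be the sorted absolute values of its coordinates, and let $u^*_s=0$ for $s>d$. Put
\[
\tp_t(u):=u^*_1+\dots+u^*_t,\qquad D_mu:=(u^*_m,u^*_{2m},u^*_{3m},\dots)\in\R^d .
\]
A symmetric norm is nondecreasing in the absolute value of each coordinate. Hence $\kappa$ is nondecreasing, with $\kappa(1)=1$. The upper bound uses $\kappa$ only through the next lemma.

\begin{lemma}[\bf Compression]\label{lem:compress}
In a symmetric space, $\|D_mc\|\le\|c\|/\kappa(m)$ for all $c$ and $m$.
\end{lemma}
\begin{proof}
The vector $D_mc$ has at most $d/m$ nonzero coordinates. The sorted form of $(D_mc)^{\oplus m}$ is coordinatewise at most $c^*$, so its norm is at most $\|c\|$.
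\end{proof}

\begin{example}\label{ex}\upshape
(a) The Lorentz norm $\ell_{p,1}$ is $\sum_j(j^{1/p}-(j-1)^{1/p})u^*_j$, and the weak $\ell_p$ norm is $\max_tt^{1/p-1}\tp_t(u)$. These two norms and $\ell_p$ satisfy $\|v^{\oplus m}\|\ge m^{1/p}\|v\|$, with equality for $v=e_1$. So $\kappa(m)=m^{1/p}$ for $m\le d$, and $\Lambda_E(K)\le K^{\bar p-2}$.

(b) For the norm $\tp_t$ we have $\tp_t(v^{\oplus m})\ge(t/d)\,m\|v\|_1$. So $\kappa(m)\ge\max\{1,tm/d\}$ and $\Lambda_E\le d/t$. A vector of $t$ ones shows that $\cube_E(1)\ge\lfloor d/t\rfloor$.

(c) If a symmetric space has cotype $q\geq2$ with constant $\beta$, then $\kappa(m)\ge m^{1/q}/\beta$, and so $\Lambda_E(K)\le\beta^qK^{q-2}$.
\end{example}

\paragraph{Distance entropy.}
The next quantity counts the centers that a fixed set of points can tell apart.

\begin{definition}[\bf Distance entropy]\label{def:entropy}
For a normed space $E$, let $H_E(N,\delta)$ be the least $H$ with the following property. For all $x_1,\dots,x_N\in E$ there is a set $\mathcal N\subseteq\R^N$ of size at most $e^H$ such that every $c$ with $\|c\|\le1$ has some $y\in\mathcal N$ with
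\[
\big|\|x_i-c\|-y_i\big|\le\delta(1+\|x_i\|)\qquad\text{for all }i.
\]
\end{definition}

\section{Prior results on majorization and concentration}

\begin{theorem}[\bf Ky Fan dominance; see~\cite{Bha97}]\label{thm:fan}
If $\tp_t(u)\le\tp_t(u')$ for all $t\le d$, then $\|u\|\le\|u'\|$ in every symmetric norm.
\end{theorem}

\begin{theorem}[\bf Standard inequalities; see~\cite{BLM13}]\label{thm:prob}
Let $g\in\{-1,1\}^N$ be a vector of independent uniform signs.
\begin{enumerate}
\item (Bernstein) Let $Z$ be a sum of independent mean-zero variables of absolute value at most $b$, with variance at most $\nu$. Then $|Z|=O(\sqrt{\nu L}+bL)$ with probability at least $1-2e^{-L}$. The expected maximum of $k$ such variables $|Z|$ obeys the same bound with $L=\log(2k)$.
\item (Symmetrization) For i.i.d.\ $x_1,\dots,x_N$ independent of $g$, and any family of functions $f$,
$\Ex\sup_f|\sum_i(f(x_i)-\Ex f(x_i))|\le2\,\Ex\sup_f|\sum_ig_if(x_i)|$.
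\item For a finite set $\mathcal U$ of Euclidean unit vectors, $\Ex\max_{u\in\mathcal U}|\langle g,u\rangle|\le\sqrt{2\ln(2|\mathcal U|)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\bf Dvoretzky; see~\cite{MS86}]\label{thm:dvo}
For all $d_0$ and $\eta>0$, the space $\ell_2^{d_0}$ embeds linearly with distortion $1+\eta$ into every normed space of large enough dimension.
\end{theorem}

\section{Technical overview}

\paragraph{Short descriptions of centers.}
To show that a sample is a coreset, it suffices to bound the number of centers that the sample can tell apart. We therefore describe a center $c$ by a short message, from which a decoder who knows $x$ can estimate $\|x-c\|$. By Theorem~\ref{thm:fan}, the decoder only needs each $\tp_t(x-c)$.

When estimating $\tp_t(x-c)$, we may ignore all but the $mt$ largest entries of $c$. This changes each coordinate by at most $c^*_{mt}$. As $t$ varies, these errors form the vector $D_mc$, whose norm is at most $\|c\|/\kappa(m)$. So $m\approx\cube_E(1/\delta)$ gives accuracy $\delta$. The remaining $mt$ entries are too many to send, but a sum of $t$ terms can be estimated by sampling coordinates at a rate of about $\delta^{-2}/t$.

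\paragraph{Why one sampling rate is not enough.}
This first scheme sends about $\delta^{-2}\cube_E(1/\delta)$ entries. For $\ell_2$ that is $\delta^{-4}$, while the correct order is $\delta^{-2}$. The loss comes from treating all entries equally. The entries of rank about $\mu t$ affect the norm by only $1/\kappa(\mu)$, so they need only relative accuracy $\delta\kappa(\mu)$. We reveal $c$ in stages, doubling the rank each time, and sample each stage at its own rate. Stage $\mu$ then costs $\delta^{-2}\mu/\kappa(\mu)^2$ entries, which is where $\Lambda_E$ comes from.

There is one obstacle: the decoder does not know which $t$ coordinates of $x-c$ are largest, and the others could add too much variance. We avoid this by tracking a \emph{lower bound} on each $|x_j-c_j|$ that only increases from stage to stage. At the correct threshold the other coordinates contribute nothing, and at any other threshold they only raise the estimate. Taking the minimum over thresholds is then safe.

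\paragraph{Size lower bounds.}
We look for point sets in which a few centers can make any chosen subset slightly farther than the rest. Choosing that subset to be the coreset exposes the coreset if it is small. A cube supplies such a set directly. For matrices we use permutation matrices as points and a diagonal sign matrix as the center. Their distance depends on the products of the signs along the cycles of the permutation, and a Reed--Muller code lets us prescribe these products for $d^{1-\beta}$ permutations independently.

\section{Our algorithm and main theorem}

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1: importance sampling.} Input: $X\subseteq E$, $k$, and a sample size $N$.
\begin{enumerate}
\item Compute a center set $A$ whose cost is $O(1)$ times the optimum. If the cost is zero, return $X$.
\item Let $a(x)\in A$ be a center nearest to $x$, and let $n_a$ be the number of $x$ with $a(x)=a$. Discard the centers with $n_a=0$.
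\item Put $\displaystyle\sigma(x):=\frac{\|x-a(x)\|^z}{\cost(X,A)}+\frac1{k\,n_{a(x)}}$ and $\Sigma:=\sum_{x\in X}\sigma(x)\in[1,2]$.
\item Draw $x_1,\dots,x_N$ independently with probabilities $\sigma(x)/\Sigma$. Return them with weights $w_i:=\Sigma/(N\sigma(x_i))$, adding the weights of repeated points.
\end{enumerate}
\end{minipage}}
\end{center}

Step 1 takes polynomial time in any metric, for example by local search over centers in $X$~\cite{GT08}. The other steps use $O(nk)$ distance evaluations. The messages described above occur only in the analysis.

\begin{theorem}[\bf Coresets for every symmetric norm]\label{thm:main}
There is a constant $K_1=K_1(z)$ such that the following holds. Let $E$ be symmetric, $\eps\in(0,1/2)$ and
\[
N\ge K_1\,k\eps^{-2}\min\{\eps^{-z},k\}\,\Lambda_E(K_1/\eps)\,\log^7(kd/\eps).
\]
Then Algorithm 1 returns an $\eps$-coreset with probability at least $0.9$.
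\end{theorem}

\subsection{Proof of the main Theorem~\ref{thm:main}}

We combine two results. The first holds in any normed space and reduces the problem to distance entropy. The second bounds that entropy and is our main technical result.

\begin{theorem}[\bf From entropy to coresets]\label{thm:sampling}
Let $E$ be a normed space, $\eps\in(0,1/8]$ and $V:=\min\{\eps^{-z},k\}$. Suppose that $H\ge\log(N/\eps)$ satisfies $H_E(N,\delta)\le H\delta^{-2}$ for all $\delta\in[\eps,1/4]$, and that $N\ge kVH\eps^{-2}\log^2(1/\eps)$. If $\cost(X,A)>0$, the output $S$ of Algorithm 1 satisfies
\[
\Ex\sup_C\frac{|\cost(S,C)-\cost(X,C)|}{\cost(X,C)}=O(\eps).
\]
\end{theorem}

\begin{theorem}[\bf Entropy of a symmetric norm]\label{thm:entropy}
There is an absolute constant $K_0$ such that, for every symmetric $E$ and $\delta\in(0,1/2]$,
\[
H_E(N,\delta)=O\big(\delta^{-2}\Lambda_E(K_0/\delta)\log^5(Nd/\delta)\big).
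\]
This holds even if the error $\delta(1+\|x_i\|)$ in Definition~\ref{def:entropy} is replaced by $\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps'$ be $\eps$ divided by a large constant. By Theorem~\ref{thm:entropy}, the entropy hypothesis of Theorem~\ref{thm:sampling} holds for $\eps'$ with $H=O(\Lambda_E(K_0/\eps')\log^5(Nd/\eps'))$. Since $\Lambda_E\le d$, the logarithm of the stated threshold for $N$ is $O(\log(kd/\eps))$. So the hypothesis on $N$ holds from that threshold on, if $K_1$ is large enough. Markov's inequality finishes the proof.
\end{proof}

\subsection{Analyzing the sample: proof of Theorem~\ref{thm:sampling}}

Scale so that $\cost(X,A)=1$, and abbreviate $\cost(C):=\cost(X,C)$. The choice of $A$ and the triangle inequality give, for every $C$,
\begin{equation}\label{eq:psi}
\cost(C)=\Omega(1),\qquad \Psi(C):=\sum_{a\in A}n_a\dist(a,C)^z=O(\cost(C)).
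\end{equation}
Let $\hat n_a$ be the total weight of the samples with $a(x_i)=a$, and let $\zeta:=\max_a|\hat n_a/n_a-1|$. The ratio $\hat n_a/n_a$ has mean $1$ and is a sum of independent terms in $[0,2k/N]$. Since $H\ge\log(2k)$, Bernstein's inequality gives $\Ex\zeta=O(\eps)$.

\paragraph{Truncation.}
Put $\theta_x:=\sigma(x)\eps^{-z}$ and
\[
\phi_C(x):=\min\{\dist(x,C)^z,\theta_x\},\qquad\phi'_C(x):=\min\{\dist(a(x),C)^z,\theta_x\}.
\]
Then
\begin{equation}\label{eq:trunc}
\dist(x,C)^z=\phi_C(x)-\phi'_C(x)+(1\pm O(\eps))\dist(a(x),C)^z .
\end{equation}
Indeed, if neither power exceeds $\theta_x$, this holds with no error. Otherwise the larger of the two distances is at least $\|x-a(x)\|/\eps$, so their $z$-th powers differ by $O(\eps)\dist(a(x),C)^z$. Now \eqref{eq:trunc} follows because $s\mapsto s-\min\{s,\theta_x\}$ is $1$-Lipschitz.

The last term of \eqref{eq:trunc} contributes $O(\eps+\zeta)\Psi(C)$ to the error of $S$, which is acceptable by \eqref{eq:psi}. We treat $\phi$ and $\phi'$ in the same way, taking $y_i:=x_i$ for $\phi$ and $y_i:=a(x_i)$ for $\phi'$. Define
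\[
R_i:=\sigma(x_i)^{1/z},\qquad s_i(C):=\min\{\dist(y_i,C)/R_i,\,1/\eps\},\qquad v_i(C):=s_i(C)^z .
\]
The weighted contribution of the $i$-th sample is $\Sigma v_i(C)/N$. By symmetrization, it suffices to prove
\begin{equation}\label{eq:goal}
\Ex\sup_C\frac{|\langle g,v(C)\rangle|}{N\cost(C)}=O(\eps).
\end{equation}

Fix the sample. Since $\|y_i-a(x_i)\|\le R_i$, we have $1+v_i(C)=O(1+\dist(a(x_i),C)^z/\sigma(x_i))$. Summing over $i$ gives $O(N+N(1+\zeta)\Psi(C))$. Each single term is $O(1+k\Psi(C))$, because $\sigma(x)\ge1/(kn_{a(x)})$, and it is also at most $1+\eps^{-z}$. By \eqref{eq:psi},
\begin{equation}\label{eq:moments}
\sum_i(1+v_i(C))=O\big(N(1+\zeta)\cost(C)\big),\qquad\max_i(1+v_i(C))=O(V\cost(C)).
\end{equation}

\begin{claim}[\bf Nets for center sets]\label{cl:net}
For each $\delta\in[\eps,1/4]$ there is a set of $\exp(O(kH\delta^{-2}))$ vectors that contains, for every $C$, a vector $\hat v$ with $|\hat v_i-v_i(C)|=O(\delta)(1+v_i(C))$ for all $i$.
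\end{claim}
\begin{proof}
Consider one center $c$. Let $y_\circ$ be a point nearest to $c$ among $y_1,\dots,y_N$, let $\rho:=\|y_\circ-c\|$, and let $I:=\{i:R_i/\eps\ge\rho\}$. For $i\notin I$ we have $s_i(c)=1/\eps$, and we set $\hat s_i:=1/\eps$. If $I\ne\emptyset$, let $\bar\rho$ be the smallest number that is at least $\rho$ in
\[
\{2^jR_i:\ i\le N,\ 0\le j\le\lceil\log_2(1/\eps)\rceil\}.
\]
Then $\bar\rho\le R_i+2\rho$ for every $i\in I$. The triple $(y_\circ,I,\bar\rho)$ takes $\poly(N/\eps)$ values.

For each triple, apply Definition~\ref{def:entropy} to the points $(y_i-y_\circ)/\bar\rho$ and the center $(c-y_\circ)/\bar\rho$. One of $\exp(H\delta^{-2})$ vectors estimates $\|y_i-c\|$, for all $i\in I$, with error at most
\[
\delta(\bar\rho+\|y_i-y_\circ\|)\le\delta(R_i+4\|y_i-c\|).
\]
Divide the $i$-th estimate by $R_i$ and clip it to $[0,1/\eps]$ to obtain $\hat s_i$. Since $4\delta\le1$,
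\[
(1-4\delta)s_i(c)-\delta\le\hat s_i\le(1+4\delta)s_i(c)+\delta .
\]
Both bounds are nondecreasing in $s_i(c)$, so they pass to the minimum over the centers of $C$. Taking $z$-th powers proves the claim.
\end{proof}

\paragraph{Chaining.}
Let $j^*:=\lfloor\log_2(1/\eps)\rfloor$ and $v^{(1)}:=0$. For $2\le j\le j^*$, let $v^{(j)}$ approximate $v(C)$ as in Claim~\ref{cl:net} with $\delta=2^{-j}$. By \eqref{eq:moments},
\begin{align*}
\|v(C)-v^{(j^*)}\|_1&=O\big(\eps N(1+\zeta)\cost(C)\big),\\
\|v^{(j)}-v^{(j-1)}\|_2&=O\big(2^{-j}\sqrt{NV(1+\zeta)}\,\cost(C)\big).
\end{align*}
As $C$ varies, the $j$-th difference has $\exp(O(kH4^j))$ possible directions. By Theorem~\ref{thm:prob}(3), the largest absolute inner product of $g$ with one of these unit vectors has expectation $O(2^j\sqrt{kH})$. Summing over $j$, the expectation in \eqref{eq:goal} conditioned on the sample is
\[
O(1+\zeta)\cdot\big(\eps+\log(1/\eps)\sqrt{kVH/N}\big)=O((1+\zeta)\eps).
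\]
Averaging over the sample proves \eqref{eq:goal} and the theorem.\qed

\subsection{Proof of the main technical Theorem~\ref{thm:entropy}}

We obtain additive error $O(\delta)$ with $\Lambda:=\Lambda_E(1/\delta)$, and rescale $\delta$ at the end. Normalize $\|e_1\|=1$, so that $\|u\|_\infty\le\|u\|\le\|u\|_1$. Round every coordinate of $c$ and of each $x_i$ toward zero to a multiple of $\delta/d$. Distances change by at most $2\delta$, and $c$ now lies in a set $G$ of at most $(3d/\delta)^d$ vectors in the unit ball.

Let $\bar\mu$ be the smallest power of two greater than $\cube_E(1/\delta)$. Below, $\mu$ always ranges over $1,2,4,\dots,\bar\mu/2$, which is at most $\log_2(2d)$ values. By Definition~\ref{def:cube},
\begin{equation}\label{eq:mu}
\mu\le\Lambda\kappa(\mu)^2\le\Lambda\delta^{-2},\qquad\kappa(\bar\mu)>1/\delta .
\end{equation}
Let $L$ be a large constant times $\log(Nd/\delta)$, and let $M:=\Lambda\delta^{-2}L\log_2^2(2d)$. Then $\mu L\le M$.

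\paragraph{The message.}
Fix $c\in G$. Let $r(j)\in\{1,\dots,d\}$ be the rank of coordinate $j$, with ties broken by index, so that $|c_j|=c^*_{r(j)}$. Let $\bar c_s$ be $c^*_s$ rounded up to an integer power of two, with $\bar c_s=0$ when $c^*_s=0$.

A \emph{seed} is a vector $h\in[0,1]^d$ with independent uniform coordinates, known to the decoder. The message consists of the sequence $(\bar c_s)$ and the triples
\[
(j,c_j,r(j))\qquad\text{for all $j$ with }h_j\le2M/r(j).
\]
The sequence is monotone and takes $O(\log(d/\delta))$ values, so it needs $O(\log^2(d/\delta))$ bits. The expected number of triples is at most $2M(1+\ln d)$. Hence, with probability at least $3/4$, the message has
\begin{equation}\label{eq:bits}
O\big(M\log^2(d/\delta)\big)=O\big(\Lambda\delta^{-2}\log^5(Nd/\delta)\big)
\end{equation}
bits.

\paragraph{Increasing lower bounds.}
Fix $x\in\{x_1,\dots,x_N\}$ and put $u:=x-c$. For $s\ge1$ define
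\[
w^s_j:=\begin{cases}|u_j|&\text{if }r(j)<s,\\ |x_j|-\bar c_s&\text{if }r(j)\ge s.\end{cases}
\]
Since $|c_j|\le\bar c_s\le2c^*_s$ in the second case, and $\bar c_s$ is nonincreasing,
\begin{equation}\label{eq:env}
|u_j|-4c^*_s\le w^s_j\le w^{s+1}_j\le|u_j| .
\end{equation}

\paragraph{The estimator.}
Fix $t\le d$. We imitate the identity $\tp_t(u)=\min_{\tau\ge0}\big(t\tau+\sum_j(|u_j|-\tau)_+\big)$. Let $\mathcal T$ be the set of nonnegative multiples of $\delta/d$ in $[x^*_t-1,x^*_t+1]$. It contains $u^*_t$, because $\|c\|_\infty\le1$. For $\tau\in\mathcal T$ put
\[
a^s_j:=(w^s_j-\tau)_+,\qquad b_j:=(|x_j|-\bar c_t-\tau)_+,\qquad I_j(s):=\max\{1,s/M\}\cdot\mathbf 1[h_j\le M/s].
\]
Note that $\Ex I_j(s)=1$. Define
\begin{equation}\label{eq:F}
F(\tau):=t\tau+\sum_jb_j+\sum_{j:\,r(j)<t}I_j(r(j))\,(a^t_j-b_j)+\sum_\mu\sum_jI_j(\mu t)\,\big(a^{2\mu t}_j-a^{\mu t}_j\big),
\end{equation}
and let $\widehat\tp_t:=\min_{\tau\in\mathcal T}F(\tau)$.

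The decoder can compute \eqref{eq:F} from $x$, the seed and the message. The first sum uses only $x$ and $\bar c_t$. Every nonzero term of the second sum comes from a transmitted triple. In the last sum, consider $j$ with $h_j\le M/(\mu t)$. If its triple was sent, its term is known. If not, then $r(j)>2M/h_j\ge2\mu t$, and its term depends only on $x_j$ and $(\bar c_s)$.

\begin{claim}[\bf All top-$t$ sums are recovered]\label{cl:top}
For a large enough absolute constant $K_2$, let
\[
e:=K_2\Big(\sum_\mu\sqrt{\mu L/M}\;D_\mu c+D_{\bar\mu}c\Big).
\]
With probability at least $3/4$, we have $|\widehat\tp_t-\tp_t(x-c)|\le\tp_t(e)$ for all $x\in\{x_1,\dots,x_N\}$ and all $t\le d$.
\end{claim}
\begin{proof}
Let $J$ be a set of $t$ coordinates on which $|u_j|$ is largest. Let $F_J(\tau)$ be \eqref{eq:F} with the last sum restricted to $j\in J$. By \eqref{eq:env} the omitted terms are nonnegative, so $F(\tau)\ge F_J(\tau)$. Since $a^t_j=b_j$ when $r(j)\ge t$, the expectation telescopes:
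\[
\Ex F_J(\tau)=t\tau+\sum_{j\notin J}a^t_j+\sum_{j\in J}a^{\bar\mu t}_j\ \ge\ \sum_{j\in J}w_j^{\bar\mu t}\ \ge\ \tp_t(u)-4t\,c^*_{\bar\mu t}.
\]
At $\tau=u^*_t$ we have $a^s_j=0$ for all $j\notin J$ and all $s$, and $a_j^s\le|u_j|-\tau$ for $j\in J$. Therefore
\[
F(u^*_t)=F_J(u^*_t),\qquad\Ex F_J(u^*_t)\le\tp_t(u).
\]
Combining these facts,
\begin{equation}\label{eq:bias}
|\widehat\tp_t-\tp_t(u)|\le4t\,c^*_{\bar\mu t}+\max_{\tau\in\mathcal T}|F_J(\tau)-\Ex F_J(\tau)| .
\end{equation}

The variable $I_j(s)-1$ has absolute value and variance at most $s/M$. So for fixed numbers $\xi_j$ and $s_j$, Bernstein's inequality gives, with probability at least $1-2e^{-L}$,
\[
\Big|\sum_j\xi_j(I_j(s_j)-1)\Big|=O\Big(\Big(\frac LM\sum_js_j\xi_j^2\Big)^{1/2}+\frac LM\max_js_j|\xi_j|\Big).
\]
We apply this to each random sum in $F_J(\tau)$.
\begin{itemize}
\item In the sum over $r(j)<t$, we have $s_j=r(j)$ and $|\xi_j|\le|c_j|+\bar c_t\le3|c_j|$. Both $\max_jr(j)|c_j|$ and $\sum_j|c_j|$, taken over these $j$, are at most $\tp_t(c)$. So the deviation is $O(\sqrt{L/M}\,\tp_t(c))$.
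\item In the sum for a given $\mu$ there are $t$ terms, with $s_j=\mu t$ and $0\le\xi_j\le4c^*_{\mu t}$ by \eqref{eq:env}. Since $\mu L\le M$, the deviation is $O(\sqrt{\mu L/M}\;t\,c^*_{\mu t})$.
\end{itemize}
There are $\poly(Nd/\delta)$ choices of $(x,t,\tau,\mu)$, so all these bounds hold together with probability at least $3/4$. Finally, $\tp_t(c)=\tp_t(D_1c)$, we have $t\,c^*_{mt}\le\tp_t(D_mc)$ for every $m$, and $\tp_t$ is additive on nonnegative nonincreasing vectors. Thus the right side of \eqref{eq:bias} is at most $\tp_t(e)$.
\end{proof}

\paragraph{Recovering the norm.}
By Lemma~\ref{lem:compress} and \eqref{eq:mu},
\[
\|e\|\le K_2\Big(\sum_\mu\frac{\sqrt{\mu L/M}}{\kappa(\mu)}+\delta\Big)\le K_2\Big(\log_2(2d)\sqrt{\Lambda L/M}+\delta\Big)=2K_2\delta .
\]
The decoder outputs $\inf\{\|y\|:\tp_t(y)\ge\widehat\tp_t\text{ for all }t\le d\}$. Suppose the conclusion of Claim~\ref{cl:top} holds. Then $y=u^*+e$ is feasible, so the output is at most $\|u\|+\|e\|$. Conversely, every feasible $y$ has $\tp_t(y^*+e)\ge\tp_t(u)$ for all $t$, so $\|y\|\ge\|u\|-\|e\|$ by Theorem~\ref{thm:fan}. The output is therefore $\|x-c\|\pm O(\delta)$.

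\paragraph{Fixing the seeds.}
Call a seed \emph{good} for $c$ if both \eqref{eq:bits} and the conclusion of Claim~\ref{cl:top} hold. A random seed is good with probability at least $1/2$. By a union bound, some list of $\lceil\log_2|G|\rceil+1$ seeds contains a good seed for every $c\in G$. Naming a seed in this list takes $O(\log(d/\delta))$ bits. Let $\mathcal N$ consist of the vectors of $N$ outputs, over all seeds in the list and all messages of length \eqref{eq:bits}. This set has the required size and accuracy.\qed

\subsection{Removing the dimension for $\ell_p$-metrics}

\begin{lemma}[\bf Entropy of $\ell_p$]\label{lem:lp}
For constant $1\le p<\infty$, every $d$ and $\delta\in(0,1/2]$, we have $H_{\ell_p^d}(N,\delta)=O(\delta^{-\bar p}\log^5(N/\delta))$.
\end{lemma}
\begin{proof}
If $\|x_i\|>1/\delta$, then $y_i=\|x_i\|$ is accurate enough. So assume that all $\|x_i\|\le1/\delta$, and add the point $x_0=0$. It suffices to achieve additive error $O(\delta)$. For $\|c\|\le1$ the vector $(\|x_i-c\|)_i$ lies in a fixed box of side $2$. At the cost of an error $\delta$, we may therefore restrict $c$ to a set $\mathcal C$ of at most $(3/\delta)^{N+1}$ centers.

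Put $\nu_j:=\sum_i|x_{ij}|^p$ and $\nu:=\sum_j\nu_j\le N\delta^{-p}$. The case $\nu=0$ is trivial. Split $c=c'+c''$, where $c'$ keeps the coordinates with $|c_j|^p\le\delta^{-p}\nu_j$. On the support of $c''$ the numbers $\nu_j$ sum to at most $\delta^p$, so setting $x_i$ to zero there moves it by at most $\delta$. Hence
\[
\|x_i-c\|=\big(\|x_i-c'\|^p+\|c''\|^p\big)^{1/p}\pm2\delta .
\]
Draw $D$ coordinates independently with probabilities $\nu_j/\nu$. Let the linear map $\Pi:\R^d\to\R^D$ list the drawn coordinates, multiplying coordinate $j$ by $(\nu/(D\nu_j))^{1/p}$. Then $\|\Pi(x_i-c')\|^p$ is the average of $D$ independent variables in $[0,(2/\delta)^p\nu]$ with mean $\|x_i-c'\|^p$. Take $D=(N/\delta)^{O(p)}$. By Bernstein's inequality and a union bound, some $\Pi$ makes all these averages accurate to within $\delta^p$, for all $i$ and all $c\in\mathcal C$.

In $\ell_p^{D+1}$, put $\tilde x_i:=(\Pi x_i,0)$ and $\tilde c:=(\Pi c',\|c''\|)$. Then $\|\tilde x_i-\tilde c\|=\|x_i-c\|\pm3\delta$, and the case $i=0$ gives $\|\tilde c\|\le3$. Apply the additive form of Theorem~\ref{thm:entropy} to the points $\tilde x_i/3$, using Example~\ref{ex}(a).
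\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lp}]
For the upper bound, apply Theorem~\ref{thm:sampling} with $H=O(\eps^{2-\bar p}\log^5(N/\eps))$, as Lemma~\ref{lem:lp} allows, and rescale $\eps$.

For the lower bound with $p\ge2$, apply Theorem~\ref{thm:lower}(2) with $v=e_1$, $m=\lfloor K^p\rfloor$ and $T=\lfloor K^z/2\rfloor$. For $p<2$, embed Euclidean space into $\ell_p^d$ with distortion $1+\eps$ by Theorem~\ref{thm:dvo}. An $\eps$-coreset of the image of a Euclidean instance is an $O(\eps)$-coreset of that instance, so the bound for $p=2$ applies.
\end{proof}

\section{Size lower bounds}

All our lower bounds come from the following configuration.

\begin{definition}[\bf Shattering]
Let $0<\gamma\le1$. A finite set $Y\subseteq E$ is \emph{$(\gamma,B)$-shattered at radius $r>0$} if every $U\subseteq Y$ has a set $C_U$ of at most $B$ centers with
\[
\dist(y,C_U)=r\ \text{ for }y\in Y\setminus U,\qquad(1+\gamma)r\le\dist(y,C_U)\le(1+10\gamma)r\ \text{ for }y\in U .
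\]
\end{definition}

\begin{lemma}[\bf Shattered sets force large coresets]\label{lem:shatter}
Let $Y$ be $(\gamma,B)$-shattered at radius $r$ in a normed space $E$, and let $\eps<\gamma/8$.
\begin{enumerate}
\item If $B=1$, then $\size_E(k,\eps)=\Omega(k|Y|)$.
\item Let $T\ge2$ be an integer and $k\ge2B$. Suppose that a set $C_\circ$ of at most $B/T$ centers is within distance $r(4T)^{-1/z}$ of every point of $Y$. Then $\size_E(k,\eps)=\Omega(kT|Y|/B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that $r=1$. In the first case put $T:=1$ and $Q:=k$. In the second put $Q:=\lfloor k/(2B)\rfloor$. Let $X$ consist of $QT$ translates of $Y$, so far apart that each is served by its own centers in all the center sets below. Let $S$ be an $\eps$-coreset of $X$. Call the $Q$ translates with the fewest points of $S$ \emph{active}. Let $U$ be the set of their points in $S$, let $W$ be the total weight of $U$, and put $n_0:=Q|Y|$. Since $|S|\ge T|U|$, it suffices to show that $|U|>n_0/(8\cdot11^z)$. Suppose not.

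We use two center sets, each of size at most $k$. Both place a translate of $C_\circ$ at every inactive translate of $Y$. At an active translate, $C_1$ uses $C_\emptyset$, and $C_2$ uses the centers that make exactly the points of $U$ far. The inactive translates cost at most $QT|Y|/(4T)=n_0/4$. Hence
\[
n_0\le\cost(X,C_1)\le\tfrac54n_0,\qquad\cost(X,C_2)-\cost(X,C_1)\le11^z\gamma|U|\le\gamma n_0/8 .
\]
The inactive translates cost at most $(1+\eps)n_0/4$ in $S$. In the first case there are none. In the second case this follows by testing $S$ on the center set that uses $C_\circ$ at every translate. Testing $S$ on $C_1$ now gives $W\ge(1-\eps)n_0-(1+\eps)n_0/4\ge n_0/2$. Therefore
\[
\gamma n_0/2\le\gamma W\le\cost(S,C_2)-\cost(S,C_1)\le\gamma n_0/8+3\eps n_0,
\]
which contradicts $\eps<\gamma/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In part 1, let $m=\cube_E(K)$ and let $v$ attain $\kappa(m)$. In both parts scale so that $\|v\|=1$, and let $v_1,\dots,v_m$ be disjoint copies of $v$. Put $\tau:=1/(4K)=25\eps$ and $\gamma:=\tau/3$, so that $\eps<\gamma/8$.

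We use one fact about a convex function $\psi$. If $\psi(0)\le1/4$ and $r:=\psi(1-\tau)\ge3/4$, then its slope beyond $1-\tau$ is at least $r-1/4\ge2r/3$. So
\begin{equation}\label{eq:slope}
\psi(1-\tau+s)\ge(1+2s/3)\,r\qquad\text{for }s\ge0 .
\end{equation}

\medskip\noindent\textbf{Part 1.}
Let $Y:=\{v_1,\dots,v_m\}$. Given $U$, take the center $c:=\tau\sum_j\xi_jv_j$, where $\xi_j=-1$ if $v_j\in U$ and $\xi_j=1$ otherwise. The function $\psi(s):=\|sv_1+\tau(v_2+\dots+v_m)\|$ is convex, with $\psi(0)\le\tau K=1/4$ and $\psi(1-\tau)\ge3/4$. By symmetry, the points outside $U$ are at distance $r=\psi(1-\tau)$ from $c$. The points of $U$ are at distance $\psi(1+\tau)$. This is at least $(1+\gamma)r$ by \eqref{eq:slope}, and at most $r+2\tau\le(1+10\gamma)r$. Apply Lemma~\ref{lem:shatter}(1).

\medskip\noindent\textbf{Part 2.}
Put $B:=mT$. There is room for $B$ further disjoint copies $u_1,\dots,u_B$ of $v$. Let
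\[
Y:=\{y_{ji}:=v_j+\tau u_i:\ j\le m,\ i\le B\}.
\]
Given $U$, take the $B$ centers $c_i:=u_i+\tau\sum_j\xi_{ji}v_j$, where $\xi_{ji}=-1$ if $y_{ji}\in U$ and $\xi_{ji}=1$ otherwise. The function
\[
f(s,s'):=\|sv_1+s'u_1+\tau(v_2+\dots+v_m)\|
\]
is convex, symmetric in its two arguments, and nondecreasing in each for $s,s'\ge0$. Put $r:=f(1-\tau,1-\tau)$. Convexity, symmetry and \eqref{eq:slope} for $\psi(s)=f(s,s)$ give
\[
f(1,1-\tau)=f(1-\tau,1)\ge f(1-\tau/2,1-\tau/2)\ge(1+\gamma)r .
\]
For $i'\ne i$ we have $\|y_{ji}-c_{i'}\|\ge f(1-\tau,1)\ge(1+\gamma)r$. The distance $\|y_{ji}-c_i\|$ equals $r$ if $y_{ji}\notin U$. If $y_{ji}\in U$ it equals $f(1+\tau,1-\tau)$, which lies between $(1+\gamma)r$ and $r+2\tau\le(1+10\gamma)r$. So $Y$ is $(\gamma,B)$-shattered at radius $r\ge3/4$.

The set $C_\circ:=\{v_1,\dots,v_m\}$ has $B/T$ points and is within distance $\tau$ of every point of $Y$. Since $T\le K^z/2$, we have $\tau\le r(4T)^{-1/z}$. Lemma~\ref{lem:shatter}(2) gives the bound $\Omega(kT|Y|/B)=\Omega(kmT)$.
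\end{proof}

\begin{remark}[\bf Arbitrary summaries]\upshape
When $B=1$ and $\eps\le\gamma/40$, any summary that reports all costs within a factor $1\pm\eps$ needs $\Omega(k|Y|)$ bits. Let $X$ be as in the proof of Lemma~\ref{lem:shatter}. Take $2^{\Omega(|X|)}$ subsets of $X$ with pairwise symmetric differences at least $|X|/4$. For two of them, say $|X_1\setminus X_2|\ge|X|/8$. Making exactly the points of $X_1\setminus X_2$ far raises the cost of $X_1$ by a factor of at least $1+\gamma/8$ and leaves the cost of $X_2$ unchanged. So their summaries must differ.
\end{remark}

\section{Limits of the characterization: proof of Theorem~\ref{thm:limits}}

\paragraph{The weak $\ell_2$ norm.}
Here $\|u\|=\max_t\tp_t(u)/\sqrt t$, and $\Lambda_E\equiv1$ by Example~\ref{ex}(a). Choose disjoint blocks of $9^j$ coordinates for $0\le j<m$, where $m=\Omega(\log d)$. Let $u_j$ equal $3^{-j}$ on the $j$-th block and zero elsewhere, so that $\|u_j\|=1$. For $9^j\le t<9^{j+1}$,
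\[
\tp_t\Big(\sum_lu_l\Big)\le\sum_{l\le j}3^l+t\,3^{-j-1}\le\tfrac52\sqrt t .
\]
Thus $r:=\frac12\|\sum_lu_l\|\le5/4$. Let $Y:=\{u_0,\dots,u_{m-1}\}$. Given $U$, take the center $\frac12\sum_l\pm u_l$, with minus signs on $U$. The points outside $U$ are at distance $r$. The points of $U$ are at distance at least $3/2\ge\frac65r$ and at most $3r$. So $Y$ is $(1/5,1)$-shattered, and Lemma~\ref{lem:shatter} proves part 1.

\paragraph{Schatten norms.}
Let $q\ge2$ be a power of two, and define the averages over complex roots
\[
A_+:=\frac1q\sum_{\omega^q=1}|1-\omega|^p,\qquad A_-:=\frac1q\sum_{\omega^q=-1}|1-\omega|^p .
\]
Both lie in $[1,2^p]$. The lower bound is Jensen's inequality, since the roots average to zero.

\begin{lemma}[\bf Shattering permutation matrices]\label{lem:schatten}
Suppose that $A_+\ne A_-$. For $t\ge1$ and $d\ge q^t$, the space $S_p^d$ contains a $(\gamma,1)$-shattered set of $\binom{q+t-2}{t-1}$ points, where $\gamma=\Omega(|A_+-A_-|)$ depends only on $p$ and $q$.
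\end{lemma}
\begin{proof}
Padding with zeros, we may assume that $d=q^t$ and index rows and columns by $\F_q^t$. Let $\mathcal P$ be the space of homogeneous polynomials of degree $q-1$ in $t$ variables over $\F_q$. Its dimension is $m:=\binom{q+t-2}{t-1}$. Each variable has degree less than $q$, so distinct members of $\mathcal P$ are distinct functions. Hence there are nonzero points $v_1,\dots,v_m\in\F_q^t$ at which the values of $f\in\mathcal P$ can be prescribed arbitrarily.

The sum $\sum_{\lambda\in\F_q}\lambda^j$ is $0$ for $0\le j<q-1$ and is $-1=1$ for $j=q-1$. The coefficient of $\lambda^{q-1}$ in $f(y+\lambda v)$ is $f(v)$. This gives the usual local decoding identity for Reed--Muller codes:
\begin{equation}\label{eq:rm}
\sum_{\lambda\in\F_q}f(y+\lambda v)=f(v)\qquad\text{for all }y,v\in\F_q^t .
\end{equation}

Let $x_i$ be the matrix of a permutation of $\F_q^t$ that acts as a $q$-cycle on every line parallel to $v_i$. Fix a nontrivial additive character $\chi:\F_q\to\{-1,1\}$. For $f\in\mathcal P$, let $c_f$ be the diagonal matrix with entries $\chi(f(y))$.

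Since $c_f$ is orthogonal and $c_f^2=I$, the matrices $x_i-c_f$ and $c_fx_i-I$ have the same singular values. The matrix $c_fx_i$ is orthogonal, with one block for each line parallel to $v_i$. Each block is a signed $q$-cycle, and by \eqref{eq:rm} the product of its signs is $\chi(f(v_i))$. Its eigenvalues are therefore the solutions of $\omega^q=\chi(f(v_i))$. As $c_fx_i-I$ is normal, its singular values are the numbers $|\omega-1|$. Thus
\[
\|x_i-c_f\|^p=\begin{cases}dA_+&\text{if }\chi(f(v_i))=1,\\ dA_-&\text{if }\chi(f(v_i))=-1.\end{cases}
\]
The $m$ signs $\chi(f(v_i))$ can be chosen freely. The ratio of the larger distance to the smaller one is $1+\gamma$, where $\gamma\le1$ and $\gamma=\Omega(|A_+-A_-|)$.
\end{proof}

For part 2, take $q=2$ and $t=\lfloor\log_2d\rfloor$. Then $A_+=2^{p-1}$ and $A_-=2^{p/2}$, which differ when $p\ne2$. The shattered set has $t$ points, and Lemma~\ref{lem:shatter} applies.

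For part 3, we use the classical Fourier series $|1-e^{\mathrm i\theta}|^p=\sum_{l\in\mathbb Z}b_le^{\mathrm il\theta}$, whose coefficients are
\[
b_l=b_{-l}=\frac{(-1)^l\,\Gamma(p+1)}{\Gamma(p/2+l+1)\,\Gamma(p/2-l+1)} .
\]
For $l>p/2$, the reflection formula turns this into
\[
b_l=-\frac{\Gamma(p+1)\sin(\pi p/2)}{\pi}\cdot\frac{\Gamma(l-p/2)}{\Gamma(l+p/2+1)} .
\]
When $p$ is not an even integer, these coefficients all have the same sign and $|b_l|=\Theta(l^{-p-1})$. In particular the series converges absolutely. Averaging it over the roots gives $A_\pm=\sum_{l\in\mathbb Z}(\pm1)^lb_{lq}$. So, for $q>p/2$,
\[
|A_+-A_-|=4\sum_{l\ge1\text{ odd}}|b_{lq}|=\Theta(q^{-p-1}).
\]
Fix $t$ and let $d=q^t$. Lemmas~\ref{lem:shatter} and~\ref{lem:schatten} give an $\eps=\Theta(q^{-p-1})$ with
\[
\size_{S_p^d}(1,\eps)=\Omega\big(q^{t-1}/(t-1)!\big).
\]
A bound $O(\eps^{-a}d^{1-\beta})$ would be $O(q^{a(p+1)+t(1-\beta)})$. Choosing $t>(1+a(p+1))/\beta$ and letting $q\to\infty$ gives a contradiction.\qed

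\end{document}
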